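\documentclass[leqno,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{intro-theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\renewcommand{\labelenumi}{\upshape(\arabic{enumi})}

\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}\newcommand{\BC}{\mathbb{C}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\Gbf}{\mathbf{G}}\newcommand{\Xbf}{\mathbf{X}}
\newcommand{\Ybf}{\mathbf{Y}}\newcommand{\Sbf}{\mathbf{S}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}\newcommand{\CE}{\mathcal{E}}
\newcommand{\CM}{\mathcal{M}}\newcommand{\CO}{\mathcal{O}}
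\newcommand{\CT}{\mathcal{T}}\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\Hscr}{\mathscr{H}}\newcommand{\Gscr}{\mathscr{G}}
\newcommand{\Sscr}{\mathscr{S}}\newcommand{\Xscr}{\mathscr{X}}
\newcommand{\Yscr}{\mathscr{Y}}
\newcommand{\Hdg}{\mathtt{Hdg}}
\newcommand{\tor}{\mathrm{tor}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\HT}{\mathrm{HT}}\newcommand{\bs}{\backslash}
\DeclareMathOperator{\spe}{sp}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGSp}{PGSp}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Tautological rings of arbitrary Shimura varieties\\ modulo an arbitrary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
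\maketitle

\noindent{\scshape Abstract.\ }
Wedhorn and Ziegler identified the tautological ring of a compactified Shimura variety in characteristic $p$ with the cohomology ring of the compact dual, for data of Hodge type, odd $p$ and hyperspecial level. We remove all three hypotheses. For every Shimura datum, prime and level, the Chern classes of flat automorphic bundles specialize to zero in the rational Chow groups of the special fiber of every proper model. On regular models they generate all relations. The proof uses the Hodge-Tate period map in place of $G$-zips and applies to all de Rham local systems with unipotent boundary monodromy. For good reduction we also determine the tautological ring of the open Shimura variety modulo homological equivalence, and in the Chow ring for three families of groups. The conjecture of Wedhorn and Ziegler in characteristic $0$ is not settled here.

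\section*{Introduction}

\subsubsection*{Tautological rings}

Let $(\Gbf,\Xbf)$ be a Shimura datum with reflex field $E$ and compact dual $\Xbf^\vee$. Let $\Sbf_K$ be its Shimura variety at a neat level $K$, and let $\Sbf_K^{\tor}$ be a smooth projective toroidal compactification. The canonical extensions of automorphic bundles are the pullbacks of vector bundles along a morphism
\[
\sigma\colon \Sbf_K^{\tor}\longrightarrow \Hdg=[\Gbf^c\bs\Xbf^\vee].
\]
Wedhorn and Ziegler \cite{WZ} call the image of $\sigma^*$ in the rational Chow ring the \emph{tautological ring}. We work over a field that splits $\Gbf$. Let $J\subset A^\bullet(\Hdg)$ be the ideal generated by the Chern classes of positive degree of the representations of $\Gbf^c$, which give the flat automorphic bundles. Then
\[
A^\bullet(\Hdg)/J\cong H^{2\bullet}(\Xbf^\vee),
\]
and we write $\bar\alpha$ for the image of a class $\alpha$ in this ring.

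According to \cite[Conjecture 7]{WZ}, the kernel of $\sigma^*$ should be $J$. In the Siegel case this is due to Esnault and Viehweg \cite{EV2}, following van der Geer \cite{vdG}. Esnault and Harris \cite{EH} proved an $\ell$-adic version for compact Shimura varieties. The main structure theorem of Wedhorn and Ziegler \cite[Theorem 8]{WZ} is the analogue of the conjecture in characteristic $p$. It assumes that $(\Gbf,\Xbf)$ is of Hodge type, that $p>2$ and that $K$ is hyperspecial at $p$.

Their proof rests on the map from the special fiber to the stack of $G$-zips, and it works whenever such a map is available on a smooth compactification. Maps to this stack have since been constructed in greater generality. See Madapusi and Youcis \cite{MY}, who work at hyperspecial level and include exceptional data for large $p$. This approach does not reach groups that are ramified at $p$, or small primes for exceptional data.

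\subsubsection*{Reduction modulo an arbitrary prime}

Let $p$ be any prime. Let $F\supset E$ be a finite extension of $\BQ_p$ that splits $\Gbf$, with ring of integers $O$ and residue field $\kappa$. A \emph{model} of a proper $F$-scheme is a proper flat $O$-scheme with this generic fiber. Every model has a specialization map $\spe$ from the Chow groups of its generic fiber to those of its special fiber.

\begin{intro-theorem}[Theorem~\ref{AllModels}]\label{Intro1}
Let $(\Gbf,\Xbf)$, $K$ and $p$ be arbitrary, and let $\Sscr$ be any model of $\Sbf^{\tor}_{K,F}$.
\begin{enumerate}
\item For every $\alpha\in J$ and every cycle class $z$ on $\Sbf^{\tor}_{K,F}$ one has $\spe(\sigma^*\alpha\cap z)=0$ in $A_\bullet(\Sscr_\kappa)$.
\item If $\Sscr$ is regular, the kernel of $\spe\circ\,\sigma^*$ is exactly $J$. In particular, if $\Sscr$ is smooth, the tautological ring of $\Sscr_\kappa$ is isomorphic to $H^{2\bullet}(\Xbf^\vee)$.
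\item If $\alpha$ has degree $j$ and $(-1)^j\bar\alpha$ is a Schubert class, then $\spe(\sigma^*\alpha\cap z)$ is effective for every effective $z$.
\end{enumerate}
\end{intro-theorem}

Assertion (2) contains the theorem of Wedhorn and Ziegler. Smooth models usually do not exist at the primes that are new here. On a suitable model the statement about rings nevertheless survives, in Fulton's bivariant Chow ring.

\begin{intro-theorem}[Theorem~\ref{RingModel}]\label{Intro2}
Let $K=K^pK_p$, where $K_p\subset\Gbf(\BQ_p)$ is any compact open subgroup. After a finite extension of $F$ there are a projective model $\Sscr$ of $\Sbf^{\tor}_{K,F}$ and an injective homomorphism of graded rings
\[
u\colon H^{2\bullet}(\Xbf^\vee)\longrightarrow A^\bullet(\Sscr_\kappa)
\]
such that $\spe(\sigma^*\alpha\cap z)=u(\bar\alpha)\cap\spe(z)$ for all $\alpha$ and $z$.
\end{intro-theorem}

Both theorems are proved in three steps.

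\paragraph*{1. Passage to infinite level.}
At infinite level at $p$, the automorphic bundles attached to representations of the Levi subgroup are pulled back from a flag variety by the Hodge-Tate period map. This is due to Scholze \cite{Sch1} and Caraiani and Scholze \cite{CS} for Hodge type. In general it follows from the work of Diao, Lan, Liu and Zhu \cite{DLLZ1}; see \cite{BP} and \cite{RC}. On the flag variety the ideal $J$ vanishes.

\paragraph*{2. Reduction of the period map.}
The period map is not algebraic. Its reduction modulo $p$, however, is an algebraic morphism on the special fiber of a model of a finite cover (Proposition~\ref{Algebraize}).

\paragraph*{3. Push forward.}
With rational coefficients, relations between cycle classes on that special fiber descend to the special fiber of every model of $\Sbf^{\tor}_{K,F}$.

\bigskip

The idea behind the second step comes from the formal models that Scholze \cite{Sch1} and Pilloni and Stroh \cite{PS} use to construct congruences between automorphic forms. Andreatta \cite{An} has compared the reduction of the period map with the Ekedahl-Oort stratification. We use the absolute integral closure as a perfectoid cover, as Bhatt does in \cite{Bh2}, and so we need no perfectoidness theorem for Shimura varieties. Working with the special fibers of all models at once goes back to Bloch, Gillet and Soul\'e \cite{BGS}. Our contribution is the application of these tools to relations in Chow groups.

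\subsubsection*{De Rham local systems}

The argument is not special to Shimura varieties.

\begin{intro-theorem}[Theorem~\ref{DeRham}]\label{Intro3}
Let $X$ be smooth and projective over a finite extension of $\BQ_p$. Let $\CV$ be the logarithmic connection attached to a de Rham $\BZ_p$-local system on the complement of a normal crossings divisor, with unipotent monodromy along the divisor. Then the Chern classes of $\CV$ of positive degree specialize to zero on every model of $X$.
\end{intro-theorem}

This applies to Gauss-Manin bundles of every weight. For families with good reduction at a large prime, the usual proof compares the Hodge filtration with the conjugate filtration (cf.\ \cite{MR}). Here nothing is assumed about $p$ or about the reduction of the family.

\subsubsection*{Structure of the tautological ring of the open Shimura variety}

Suppose that $\Sscr$ is smooth and that the closure of the boundary is a relative normal crossings divisor. For a given Shimura variety such a model exists for almost all $p$. Let $\CT_\kappa$ be the tautological ring of the complement of the boundary in $\Sscr_\kappa$. It is a quotient of $H^{2\bullet}(\Xbf^\vee)$ by Theorem~\ref{Intro1}. It was computed by van der Geer \cite{vdG} in the Siegel case and by Cooper \cite{Co1} in the Hilbert case. Cooper \cite{Co2} has conjectured that the additional relations come from sub flag varieties.

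The compact dual $\Ybf^\vee$ of a proper rational boundary component $\Ybf$ embeds into $\Xbf^\vee$. Let $\CB\subset H^{2\bullet}(\Xbf^\vee)$ be the sum of the images of the Gysin maps of these embeddings.

\begin{intro-theorem}[Theorem~\ref{OpenRing}]\label{Intro4}
The quotient of $\CT_\kappa$ by homological equivalence is $H^{2\bullet}(\Xbf^\vee)/\CB$. One has $\CT_\kappa\cong H^{2\bullet}(\Xbf^\vee)/\CB$ for Hilbert-Siegel varieties, for the Shimura varieties of quadratic spaces over $\BQ$ of signature $(n,2)$ with $n\ge3$, and whenever all proper rational boundary components are points.
\end{intro-theorem}

The cohomological input (Proposition~\ref{BettiKernel}) is close to Franke's description of the contribution of invariant forms to the cohomology of arithmetic groups \cite{Fr}, and it can presumably be extracted from his work. We give a direct proof. We do not know whether $\CB$ vanishes in the Chow ring for the remaining groups.

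We also do not prove the conjecture in characteristic $0$. The cycles constructed here do not lift in general, since Theorem~\ref{Intro1}\,(3) is false before specialization (Subsection~\ref{Hilbert}).

\subsubsection*{Structure of the paper}

Section~\ref{CHOW} collects facts on specialization. Section~\ref{PERIOD} carries out Steps 2 and 3 for an arbitrary smooth projective variety. Theorems~\ref{Intro1} and~\ref{Intro2} are deduced in Section~\ref{TAUT}, and Section~\ref{OPEN} treats the open Shimura variety. Section~\ref{APP} contains Theorem~\ref{Intro3} and a form of Hirzebruch-Mumford proportionality for bad reduction. We end with examples in Section~\ref{EXAMPLE}.

\subsection*{Notation}

Throughout, $F$ is a finite extension of $\BQ_p$ with ring of integers $O$ and residue field $\kappa$. Chow groups and singular cohomology have rational coefficients unless stated otherwise. For a scheme $T$ of finite type over a field, $A^\bullet(T)$ is the bivariant Chow ring \cite[17.3]{Fu}. It acts on $A_\bullet(T')$ for every $T$-scheme $T'$ of finite type. If $T$ is smooth, it is the usual Chow ring and we identify it with $A_\bullet(T)$. A class is \emph{effective} if it is a nonnegative rational combination of classes of subvarieties. The adic space of an $F$-scheme $X$ is denoted by $X^{\ad}$.

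\section{Chow Groups of Special Fibers}\label{CHOW}

\subsection{Specialization}

Let $X$ be a smooth projective $F$-scheme and $\Xscr$ a model of $X$. The map
\[
\spe\colon A_\bullet(X)\longrightarrow A_\bullet(\Xscr_\kappa)
\]
sends a subvariety to the cycle of the special fiber of its closure \cite[20.3]{Fu}. It preserves effectivity and commutes with proper push forward, in particular with degrees. It also commutes with the Chern classes of vector bundles on $\Xscr$. None of this requires $X$ to be smooth. If $\Xscr$ is smooth, $\spe$ is a ring homomorphism. Any two models are dominated by a third, namely the closure of $X$ in their product.

\begin{definition}
A class $\alpha\in A^\bullet(X)$ is \emph{zero modulo $p$} if $\spe(\alpha\cap z)=0$ for every model of $X$ and every $z\in A_\bullet(X)$. It is \emph{effective modulo $p$} if $\spe(\alpha\cap z)$ is effective for every model and every effective $z$.
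\end{definition}

\begin{lemma}\label{Cover}
Let $F'/F$ be finite and let $f\colon X'\to X_{F'}$ be a surjective morphism of smooth projective $F'$-schemes. If the pullback of $\alpha\in A^\bullet(X)$ to $X'$ is zero (resp.\ effective) modulo $p$, then so is $\alpha$.
\end{lemma}

\begin{proof}
Let $\Xscr$ be a model of $X$. Taking the closure of a graph, we find a model $\Xscr'$ of $X'$ over $O_{F'}$ such that $X'\to X$ extends to $g\colon\Xscr'\to\Xscr$. Every cycle $z$ on $X$ has the form $g_*z'$, and we can take $z'$ effective if $z$ is. If $e$ is the ramification index of $F'/F$, then $\spe(\alpha\cap z)=e\,g_*\spe(g^*\alpha\cap z')$.
\end{proof}

\subsection{Finite Quotients}

\begin{lemma}\label{Quotient}
Let $q\colon T'\to T$ be a finite surjective morphism of $\kappa$-schemes of finite type. Suppose that a finite group $\Gamma$ acts on $T'$ over $T$, transitively on geometric fibers. There is a homomorphism of graded rings $A^\bullet(T')^\Gamma\to A^\bullet(T)$, $c\mapsto c_T$, such that
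\[
c_T\cap q_*z'=q_*(c\cap z')
\]
for every $T$-scheme $V$ of finite type and every $z'\in A_\bullet(V\times_TT')$.
\end{lemma}

\begin{proof}
Put $V'=V\times_TT'$. The map $V'/\Gamma\to V$ is a finite universal homeomorphism. Hence $q_*$ identifies $A_\bullet(V)$ with the coinvariants $A_\bullet(V')_\Gamma$ (cf.\ \cite[Example 1.7.6]{Fu}). An invariant class $c$ acts on these coinvariants. The resulting operators commute with proper push forward, flat pullback and refined Gysin maps, because $c$ and the surjections $q_*$ do. So they define a class $c_T$. This construction respects composition.
\end{proof}

\section{Reduction of Period Maps}\label{PERIOD}

In this section $X$ is a connected smooth projective $F$-scheme. We fix a projective model $\Xscr_0$ and an algebraic closure $\Omega$ of the function field $F(X)$. We put $\Pi=\Gal(\Omega/F(X))$.

\subsection{The Absolute Integral Closure}

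For a finite extension $\Omega'\subset\Omega$ of $F(X)$, let $\Xscr_{\Omega'}$ be the normalization of $\Xscr_0$ in $\Omega'$ and let $X_{\Omega'}$ be its generic fiber. Let $\CC$ be the system of all blow-ups of the schemes $\Xscr_{\Omega'}$ in ideals containing a power of $p$. It is cofiltered: given two members, pass to the compositum of the fields and blow up the product of the ideals. Using Galois extensions and products of conjugate ideals, one sees that the $\Pi$-stable members are cofinal. We write $\widehat{\Xscr}'$ for the $p$-adic completion of $\Xscr'\in\CC$.

Let $\Spec R\subset\Xscr_0$ be open and let $R^+$ be the integral closure of $R$ in $\Omega$. This is a normal domain in which every element is a $p$-th power, so Frobenius induces a bijection $R^+/p^{1/p}\to R^+/p$. Hence the $p$-adic completion gives an affinoid perfectoid space $\Spa(\widehat{R^+}[1/p],\widehat{R^+})$. These spaces glue to a quasi-compact and quasi-separated perfectoid space $Z$ over $X^{\ad}$, on which $\Pi$ acts.

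\begin{lemma}\label{Limit}
The limit of the locally ringed spaces $\widehat{\Xscr}'$, $\Xscr'\in\CC$, has underlying space $|Z|$. Its structure sheaf $\CA$ has no $p$-torsion, and there is a $\Pi$-equivariant map $\CA\to\CO_Z^+$ that induces isomorphisms
\begin{equation}\label{EqApprox}
\CA/p^n\cong\CO_Z^+/p^n,\qquad \CA[1/p]/p^n\CA\cong\CO_Z/p^n\CO_Z^+\qquad(n\ge0).
\end{equation}
\end{lemma}

\begin{proof}
The affinoid pieces of $Z$ are given by the completed direct limits of the corresponding pairs for the $X_{\Omega'}^{\ad}$. Hence $|Z|=\varprojlim|X^{\ad}_{\Omega'}|$, and every rational subset $U$ of such a piece is the preimage of a rational subset $U_{\Omega'}$ at finite level \cite[2.4.2]{SW}.

The ring $\CO_Z^+(U)$ is the $p$-adic completion of $\varinjlim\CO^+(U_{\Omega'})$. Indeed, reduced affinoid algebras and perfectoid algebras are uniform, and both constructions have the same universal property among complete uniform Tate pairs. Thus $\CO_Z^+/p^n$ is the direct limit of the inverse images of the sheaves $\CO^+_{X_{\Omega'}}/p^n$.

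By Raynaud's theory, $(|X^{\ad}_{\Omega'}|,\CO^+)$ is the limit of the admissible blow-ups of $\widehat{\Xscr}_{\Omega'}$ (see \cite[8.1.2]{Bh1}). These blow-ups are the completions of members of $\CC$. Passing to the limit over $\Omega'$ gives everything except the second isomorphism. That one follows from the first, since both sheaves have no $p$-torsion and $\CO_Z=\CO_Z^+[1/p]$.
\end{proof}

\subsection{Period Data}

Let $\Hscr$ be the quotient of a split reductive group over $O$ by a parabolic subgroup. A morphism $\pi\colon Z\to\Hscr_F^{\ad}$ over $F$ induces a morphism of locally ringed spaces
\[
\pi^+\colon(|Z|,\CO_Z^+)\longrightarrow\Hscr.
\]
To see this, embed $\Hscr$ into a projective space and divide locally by a coordinate of maximal absolute value. For a vector bundle $\CW$ on $\Hscr$, the sheaf $\pi^{+*}\CW$ is a locally free $\CO_Z^+$-lattice in $\pi^*\CW$.

\begin{definition}\label{DefPeriod}
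A \emph{period datum} on $X$ consists of $\Hscr$ and $\pi$ as above, vector bundles $\CW_1,\dots,\CW_m$ on $\Hscr$, vector bundles $\CE_1,\dots,\CE_m$ on $X$, and isomorphisms $\pi^*\CW_i\cong\CE_i|_Z$. We require that the resulting lattices $\Lambda_i=\pi^{+*}\CW_i\subset\CE_i|_Z$ are stable under $\Pi$.
\end{definition}

\begin{proposition}\label{Algebraize}
Given a period datum, there are a $\Pi$-stable $\Xscr'\in\CC$, a morphism $h\colon\Xscr'_\kappa\to\Hscr_\kappa$ and vector bundles $\CE_i'$ on $\Xscr'$ with the following properties.
\begin{enumerate}
\item The generic fiber of $\CE'_i$ is isomorphic to the pullback of $\CE_i$.
\item The special fiber of $\CE_i'$ is isomorphic to $h^*\CW_i$.
\item One has $\gamma^*\CE_i'\cong\CE_i'$ for all $\gamma\in\Pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $i$, as the finitely many bundles can be treated together. Choose a coherent extension of $\CE$ to $\Xscr_0$ and let $\CM$ be its pullback to $(|Z|,\CA)$. The $\CA[1/p]$-module $\CM[1/p]$ is the pullback of $\CE^{\ad}$, so it is locally free. Let $\Lambda^\circ\subset\CM[1/p]$ be the preimage of $\Lambda$. It is stable under $\Pi$.

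We claim that $\Lambda^\circ$ is a locally free $\CA$-module with
\begin{equation}\label{EqLattice}
\Lambda^\circ[1/p]=\CM[1/p],\qquad\Lambda^\circ/p=\Lambda/p.
\end{equation}
This is a local question. Let $e$ be a basis of $\CM[1/p]$ and let $eB$ be a basis of $\Lambda$, where $B\in\GL_r(\CO_Z)$. By \eqref{EqApprox} we can locally approximate $B$ and $B^{-1}$ by matrices $B'$ and $B''$ over $\CA[1/p]$. We do this so closely that $B^{-1}B'$ and $B'B''$ are congruent to $1$ modulo $p\CO_Z^+$. By \eqref{EqApprox} again, $B'B''$ lies in $1+pM_r(\CA)$. It is therefore invertible, since $p$ lies in the maximal ideal of every stalk of $\CA$. So $eB'$ is a basis both of $\CM[1/p]$ and of $\Lambda$. Now \eqref{EqApprox} with $n=0$ shows that $\Lambda^\circ$ is free on $eB'$, and the claim follows.

Both $\CM$ and $\Lambda^\circ$ are finitely presented, and $|Z|$ is quasi-compact and quasi-separated. By \eqref{EqLattice} there are thus maps $\CM\to\Lambda^\circ$ and $\Lambda^\circ\to\CM$ whose composites are a power of $p$. Consider the following data on the limit:
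\begin{itemize}
\item the locally free module $\Lambda^\circ$ and these two maps;
\item the morphism $(|Z|,\CA/p)\to\Hscr$ induced by $\pi^+$, which amounts to an invertible $\CA/p$-module with finitely many generating sections satisfying finitely many equations;
\item the isomorphism of $\Lambda^\circ/p$ with the pullback of $\CW$ under this morphism.
\end{itemize}
All these data are of finite presentation, so they descend to some $\widehat{\Xscr}'$ \cite[Ch.~0, \S4.2]{FK}. We may take $\Xscr'$ stable under $\Pi$, and then $\Pi$ acts on it through a finite quotient. The finitely many conjugates of the descended bundle become isomorphic in the limit, because $\Lambda^\circ$ is $\Pi$-stable. They are therefore already isomorphic on a further $\Pi$-stable member of $\CC$, by which we replace $\Xscr'$.

As $\Xscr'$ is proper over $O$, Grothendieck's existence theorem algebraizes the descended bundle to a vector bundle $\CE'$ on $\Xscr'$. It also algebraizes the two maps and the isomorphisms between the conjugates. This gives (1) and (3). The last two data give $h$ and (2).
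\end{proof}

Let $\Phi$ be a rational polynomial in the Chern classes of $m$ vector bundles. We write $\Phi(\CE)\in A^\bullet(X)$ and $\Phi(\CW)\in A^\bullet(\Hscr_\kappa)$ for its values on the two families of bundles.

\begin{theorem}\label{General}
Consider a period datum on $X$ such that the Chern classes of the $\CW_i$ generate $A^\bullet(\Hscr_\kappa)$. There are a projective model $\Xscr$ of $X$ and a homomorphism of graded rings $u\colon A^\bullet(\Hscr_\kappa)\to A^\bullet(\Xscr_\kappa)$ such that the following hold on every model $\Yscr$ dominating $\Xscr$.
\begin{enumerate}
\item One has $\spe(\Phi(\CE)\cap z)=u(\Phi(\CW))\cap\spe(z)$ for all $\Phi$ and all $z\in A_\bullet(X)$.
\item If $\eta\in A^\bullet(\Hscr_\kappa)$ and $y\in A_\bullet(\Yscr_\kappa)$ are effective, then so is $u(\eta)\cap y$.
\end{enumerate}
In particular, if $\Phi(\CW)$ is zero (resp.\ effective), then $\Phi(\CE)$ is zero (resp.\ effective) modulo $p$.
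\end{theorem}

\begin{proof}
Take $\Xscr'$, $h$ and $\CE_i'$ from Proposition~\ref{Algebraize}. Let $\Gamma$ be the finite group through which $\Pi$ acts on $\Xscr'$, and let $q\colon\Xscr'\to\Xscr=\Xscr'/\Gamma$ be the quotient. It is projective and flat over $O$, and its generic fiber is $X$ because $X$ is normal. By (2) and (3) of the proposition, $h^*$ takes values in $A^\bullet(\Xscr'_\kappa)^\Gamma$. Let $u$ be its composite with the map of Lemma~\ref{Quotient}.

Put $\Yscr'=\Yscr\times_{\Xscr}\Xscr'$ and write $z=q_*z'$ for a cycle $z'$ on the generic fiber of $\Yscr'$. Then
\begin{align*}
\spe(\Phi(\CE)\cap z)&=q_*\spe(\Phi(\CE')\cap z')=q_*\bigl(\Phi(\CE'|_{\Xscr'_\kappa})\cap\spe(z')\bigr)\\
&=q_*\bigl(h^*\Phi(\CW)\cap\spe(z')\bigr)=u(\Phi(\CW))\cap\spe(z).
\end{align*}
This proves (1).

For (2), write $y=q_*y'$ with $y'$ effective. It is then enough to show that $h^*[V]\cap[V']$ is effective for subvarieties $V\subset\Hscr_\kappa$ and $V'\subset\Yscr'_\kappa$. This class is the intersection of $V'\times V$ with the graph of $V'\to\Hscr_\kappa$. The normal bundle of the graph is the pullback of the tangent bundle of $\Hscr_\kappa$, which is globally generated. By \cite[Theorem 12.1]{Fu} the class is effective after a finite extension of $\kappa$. Pushing forward, it is effective over $\kappa$.

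Finally, every model of $X$ is dominated by a model that also dominates $\Xscr$. The last assertion follows from (1) and (2) by push forward.
\end{proof}

\subsection{Pullback from the Pro-Kummer-\'Etale Site}

In the literature, period maps on compactifications are constructed on the pro-Kummer-\'etale site of \cite{DLLZ2}. The next lemma transports them to $Z$.

Let $D\subset X$ be a normal crossings divisor. Let $(X_n)$ be a tower of normalizations of $X$ in finite \'etale covers of $X\setminus D$. It defines an object $X_\infty$ of the pro-Kummer-\'etale site with underlying space $\varprojlim|X_n^{\ad}|$. We write $\widehat\CO$ for the completed structure sheaf. A compatible system of points of $X_n(\Omega)$ over the generic point of $X$ gives compatible morphisms $Z\to X_n^{\ad}$, and hence a continuous map $\nu\colon|Z|\to|X_\infty|$.

\begin{lemma}\label{Kummer}
The map $\nu$ underlies a morphism of ringed spaces $(|Z|,\CO_Z)\to(|X_\infty|,\widehat\CO)$ over $X^{\ad}$, compatibly with automorphisms.
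\end{lemma}

\begin{proof}
Let $U\subset X_\infty$ be the preimage of a small affinoid open at finite level. Extracting all roots of unity and of local coordinates gives a profinite Kummer \'etale Galois cover $\tilde U\to U$ that is log affinoid perfectoid \cite[\S\S5.3, 6.1]{DLLZ2}. If $\Delta$ is its Galois group, then $\widehat\CO(U)$ consists of the $\Delta$-invariant functions on the perfectoid space $\tilde U$.

Let $U^\diamond$ be the limit of the diamonds at finite level. The map $\tilde U\to U^\diamond$ is a v-cover. The group $\Delta$ acts transitively on its geometric fibers, since this holds at each finite level. So the two pullbacks of an invariant function to $\tilde U\times_{U^\diamond}\tilde U$ agree at all geometric points and are equal. The structure sheaf is a v-sheaf \cite[Theorem 8.7]{Sch2}. Hence the function descends uniquely to $U^\diamond$, and we can pull it back to $\nu^{-1}(U)\subset Z$. The result is determined by its values at geometric points. This shows that it is independent of choices and compatible with restrictions and automorphisms.
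\end{proof}

A map from $X_\infty$ to a flag variety is given locally on $|X_\infty|$ by coordinates in $\widehat\CO$. An isomorphism between a bundle pulled back from the flag variety and one pulled back from $X$ is given locally by a matrix over $\widehat\CO$. By the lemma, both can be pulled back to $Z$.

\section{The Tautological Ring of a Toroidal Compactification}\label{TAUT}

\subsection{Automorphic Bundles and the Hodge-Tate Period Map}

Let $(\Gbf,\Xbf)$ be a Shimura datum, $K$ a neat level and $d=\dim\Xbf$. As in \cite{DLLZ1}, $\Gbf^c$ is the quotient of $\Gbf$ by the smallest central $\BQ$-torus such that the center of the quotient has the same split rank over $\BQ$ and over $\BR$. This agrees with the group in \cite{WZ} when the connected center splits over a CM field. Toroidal compactifications are smooth and projective, with a strict normal crossings divisor as boundary.

Assume that $F$ contains $E$ and splits $\Gbf$. Choose a Hodge cocharacter of $\Gbf^c_F$. It determines opposite parabolic subgroups $P$ and $P^{\rm opp}$ with common Levi subgroup $L$, where $\Xbf^\vee_F=\Gbf^c_F/P$. Then $\Hdg_F$ is the classifying stack of $P$. We abbreviate $A^\bullet(\Hdg_F)$ to $A^\bullet(\Hdg)$. For a split maximal torus $T\subset L$, this ring consists of the invariants of the Weyl group of $L$ in $\mathrm{Sym}(X^*(T)_\BQ)$; see \cite[\S5.1]{WZ}. It is generated by the Chern classes of finitely many irreducible representations of $L$.

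Put $\mathrm{Fl}=\Gbf^c_F/P^{\rm opp}$. A representation $W$ of $L$ defines equivariant bundles on $\Xbf^\vee_F$ and on $\mathrm{Fl}$. We denote the latter by $\CW$, and we write $\CV(W)=\sigma^*W$ for the automorphic bundle on $\Sbf^{\tor}_{K,F}$. By Borel's presentation of the Chow ring of a flag variety (see \cite{Dem}), Chern classes give isomorphisms
\begin{equation}\label{EqBorel}
H^{2\bullet}(\Xbf^\vee)=A^\bullet(\Xbf^\vee_F)\cong A^\bullet(\Hdg)/J\cong A^\bullet(\mathrm{Fl}).
\end{equation}
A Chevalley involution acts by $-1$ on $X^*(T)$ and interchanges $P$ and $P^{\rm opp}$. Hence \eqref{EqBorel} sends a Schubert class of degree $j$ on $\Xbf^\vee$ to $(-1)^j$ times a Schubert class on $\mathrm{Fl}$.

Suppose that $K=K^pK_p$. The normalizations of $\Sbf^{\tor}_K$ in the varieties $\Sbf_{K^pK_p'}$, for $K'_p\subset K_p$, form a pro-Kummer-\'etale tower. Let $\Sbf^{\tor}_\infty$ be its base change to $\BC_p$. We use the following known theorem.

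\begin{theorem}[{\cite{DLLZ1}; see \cite[\S4.4]{BP} and \cite[\S4]{RC}}]\label{HTMap}
There is a period map
\[
\pi_{\HT}\colon(\Sbf^{\tor}_\infty,\widehat\CO)\longrightarrow\mathrm{Fl}^{\ad}_{\BC_p}
\]
that is equivariant for $K_p\times\Gal(\bar F/F)$. For every irreducible representation $W$ of $L$, the bundle $\pi_{\HT}^*\CW$ is equivariantly isomorphic to a Tate twist of $\CV(W)\otimes\widehat\CO$.
\end{theorem}

There is no hypothesis here on $(\Gbf,\Xbf)$, on $p$ or on $K_p$.

\subsection{Description of the Tautological Ring}

As in \cite{WZ}, injectivity will come from Poincar\'e duality and the ampleness of a line bundle on the minimal compactification.

\begin{lemma}\label{Pairing}
Suppose that $\sigma^*$ sends every element of $J$ of degree $d$ to a zero cycle of degree $0$. Then for every homogeneous $\alpha\in A^\bullet(\Hdg)\setminus J$ there is a $\beta$ of complementary degree with $\deg\sigma^*(\alpha\beta)\neq0$.
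\end{lemma}

\begin{proof}
The logarithmic canonical bundle is the pullback under $\sigma$ of a line bundle $\omega$. A positive power of it is also the pullback of an ample line bundle on the minimal compactification \cite[Proposition 3.4]{Mu}. So $\deg\sigma^*c_1(\omega)^d>0$. By the hypothesis, $c_1(\omega)^d$ is not in $J$, and hence it spans $H^{2d}(\Xbf^\vee)$. Poincar\'e duality on $\Xbf^\vee$ now gives a $\beta$ with $\alpha\beta\equiv c_1(\omega)^d$ modulo $J$.
\end{proof}

\begin{theorem}\label{RingModel}
Let $K=K^pK_p$. After a finite extension of $F$ there are a projective model $\Sscr$ of $\Sbf^{\tor}_{K,F}$ and an injective homomorphism of graded rings $u\colon H^{2\bullet}(\Xbf^\vee)\to A^\bullet(\Sscr_\kappa)$ such that the following hold on every model dominating $\Sscr$.
\begin{enumerate}
\item One has $\spe(\sigma^*\alpha\cap z)=u(\bar\alpha)\cap\spe(z)$ for all $\alpha\in A^\bullet(\Hdg)$ and all $z$.
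\item For a Schubert class $\eta$ of degree $j$, the operator $(-1)^ju(\eta)$ preserves effective classes on the special fiber.
\end{enumerate}
\end{theorem}

\begin{proof}
The compact group $K_p$ fixes the barycenter of a facet in the building of $\Gbf^{\ad}_F$. This point becomes hyperspecial over a sufficiently ramified finite extension (cf.\ \cite[Lemma 2.4]{La}). After enlarging $F$, there is thus a split reductive model $\Gscr$ of $\Gbf^c_F$ over $O$ such that $K_p$ maps into $\Gscr(O)$. Choose the Hodge cocharacter over $O$. Then $L$ and $P^{\rm opp}$ extend over $O$, and we obtain a smooth model $\Hscr$ of $\mathrm{Fl}$. Specialization identifies $A^\bullet(\mathrm{Fl})$ with $A^\bullet(\Hscr_\kappa)$ and preserves Schubert classes.

Let $W_1,\dots,W_m$ be irreducible representations of $L$ whose Chern classes generate $A^\bullet(\Hdg)$. Choose lattices in them that are stable under the model of $L$. These give $\Gscr$-equivariant bundles $\CW_i$ on $\Hscr$.

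Let $X$ be a connected component of $\Sbf^{\tor}_{K,F}$ and put $\CE_i=\CV(W_i)|_X$. Choose an embedding $\bar F\subset\Omega$ and a lift of the generic point of $X$ to an $\Omega$-point of the tower. By Lemma~\ref{Kummer}, Theorem~\ref{HTMap} yields a morphism $\pi\colon Z\to\Hscr_F^{\ad}$. Since $\Omega$ contains all roots of unity, the Tate twists are trivial on $Z$, and we get isomorphisms $\pi^*\CW_i\cong\CE_i|_Z$.

By the equivariance in Theorem~\ref{HTMap}, an element of $\Pi$ acts on $\pi^*\CW_i$ through an element of the image of $K_p$ and a power of the cyclotomic character. The former lies in $\Gscr(O)$, which acts on $\Hscr$ and on $\CW_i$. The latter is a $p$-adic unit. So $\Pi$ preserves the lattices $\pi^{+*}\CW_i$, and we have a period datum on $X$.

Apply Theorem~\ref{General} to each component and take the disjoint union of the resulting models. In view of \eqref{EqBorel} we obtain $\Sscr$ and $u$ satisfying (1) and (2). Since specialization preserves degrees, (1) gives
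\[
\deg\sigma^*\alpha=\deg\bigl(u(\bar\alpha)\cap[\Sscr_\kappa]\bigr)\qquad\text{for }\alpha\in A^d(\Hdg).
\]
So the hypothesis of Lemma~\ref{Pairing} holds, and its conclusion shows that $u$ is injective.
\end{proof}

If $\Sscr$ is a smooth model, we define the \emph{tautological ring of $\Sscr_\kappa$} as the image of the ring homomorphism $\spe\circ\,\sigma^*$. When $\sigma$ extends to $\Sscr$, as it does in \cite[\S5.3]{WZ}, this is the ring generated by the Chern classes of the automorphic bundles on $\Sscr_\kappa$.

\begin{theorem}\label{AllModels}
Let $K$ be any neat level, let $F\supset E$ split $\Gbf$, and let $\alpha\in A^j(\Hdg)$.
\begin{enumerate}
\item The class $\sigma^*\alpha$ is zero modulo $p$ if and only if $\alpha\in J$.
\item For a regular model $\Sscr$ of $\Sbf^{\tor}_{K,F}$, the kernel of $\spe\circ\,\sigma^*\colon A^\bullet(\Hdg)\to A_\bullet(\Sscr_\kappa)$ is $J$. For a smooth model, the tautological ring of $\Sscr_\kappa$ is isomorphic to $H^{2\bullet}(\Xbf^\vee)$.
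\item If $(-1)^j\bar\alpha$ is a Schubert class, then $\sigma^*\alpha$ is effective modulo $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove (3) and the ``if'' part of (1). The morphisms $\sigma$ are compatible with shrinking $K$ and refining the cone decomposition. By Lemma~\ref{Cover} we may therefore assume that $K=K^pK_p$ and that $F$ is as in Theorem~\ref{RingModel}. That theorem gives both claims on all models dominating the one it provides. They follow on every model by push forward.

In particular the hypothesis of Lemma~\ref{Pairing} holds for the original $K$ and $F$. Let $\alpha\notin J$ and choose $\beta$ as in that lemma. Then $\spe(\sigma^*\alpha\cap\sigma^*\beta)$ has nonzero degree, which completes (1).

Now let $\Sscr$ be regular. Every vector bundle on the generic fiber extends to a coherent sheaf on $\Sscr$, and this sheaf has a finite locally free resolution. So $\sigma^*\beta$ is the restriction of a polynomial $\tilde\beta$ in Chern classes of vector bundles on $\Sscr$. Then
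\[
\deg\bigl(\tilde\beta\cap\spe(\sigma^*\alpha)\bigr)=\deg\sigma^*(\alpha\beta)\ne0,
\]
and hence $\spe(\sigma^*\alpha)\neq0$. This proves (2).
\end{proof}

Rational Chow groups inject under field extensions, so (2) remains true over $\bar\kappa$.

\section{The Tautological Ring of the Open Shimura Variety}\label{OPEN}

\subsection{Boundary Components}\label{Boundary}

We first work over $\BC$. Fix a component $\Xbf^+$ of $\Xbf$. Every component of $\Sbf_K(\BC)$ has the form $S=\Gamma\bs\Xbf^+$ for a neat arithmetic group $\Gamma\subset\Gbf^{\ad}(\BQ)^+$. Let $\bar S$ be its closure in $\Sbf^{\tor}_K(\BC)$.

On a smooth projective variety, a flat logarithmic connection with nilpotent residues has trivial Chern classes in rational cohomology \cite[Appendix B]{EV1}. So $\sigma^*$ induces a ring homomorphism
\[
\tau\colon H^\bullet(\Xbf^\vee)\longrightarrow H^\bullet(\bar S).
\]
It is nonzero in degree $2d$ by the proof of Lemma~\ref{Pairing}. The ring $H^\bullet(\Xbf^\vee)$ is generated by Chern classes of $\Gbf^{\ad}$-equivariant bundles. In studying $\tau$ we may therefore assume that $\Gbf$ is adjoint, and we do so until the end of Subsection~\ref{Betti}.

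We recall some facts from \cite[Ch.~III]{AMRT} and \cite[Ch.~4]{Pi}. Let $\Ybf$ be a proper rational boundary component of $\Xbf^+$ and let $Q\subset\Gbf$ be the parabolic subgroup normalizing it. The unipotent radical of $Q$ contains a vector group $U$ over $\BQ$, with an open convex cone $C\subset\Lie U(\BR)$. Let $H$ be the derived group of the hermitian part of a rational Levi subgroup of $Q$. It is a semisimple $\BQ$-group that centralizes $U$.
\begin{itemize}
\item[(a)] There is a point $x_0\in\Xbf^\vee$ such that $x=\exp(iN)x_0$ lies in $\Xbf^+$ for all $N\in C$. The inclusion $H(\BR)^+x\subset H(\BC)x$ is the Borel embedding of $\Ybf$ into its compact dual $\Ybf^\vee$.
\item[(b)] The open $Q(\BC)$-orbit $\Xbf^\vee_Q$ in $\Xbf^\vee$ contains $\Xbf^+$. It is a bundle of affine spaces over $\Ybf^\vee$, and the embedding $\iota_\Ybf\colon\Ybf^\vee\to\Xbf^\vee$ from (a) is a section of this bundle.
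\item[(c)] The group $Q$ is the Jacobson-Morozov parabolic of every $N\in C$. In particular it contains the centralizer of $N$.
\item[(d)] The logarithm of the monodromy around any boundary divisor of $\bar S$ lies in the cone $C$ of some $\Ybf$.
\end{itemize}
The homotopy class of $\iota_\Ybf$ does not depend on $N$. We define the ideal
\[
\CB=\sum_{\Ybf}\iota_{\Ybf*}H^\bullet(\Ybf^\vee)\subset H^\bullet(\Xbf^\vee).
\]

\subsection{Relations in Cohomology}\label{Betti}

\begin{lemma}\label{Divisor}
Let $\Delta$ be a boundary divisor of $\bar S$ and let $\Ybf$ be as in \textup{(d)}. If $\alpha\in H^\bullet(\Xbf^\vee)$ satisfies $\iota_\Ybf^*\alpha=0$, then $\tau(\alpha)|_\Delta=0$.
\end{lemma}

\begin{proof}
On the part of $S$ near $\Delta$, the logarithm $N_1$ of the monodromy around $\Delta$ is a flat section of the adjoint bundle. By (c) it reduces the flat $\Gbf$-torsor to $Q$.

Take local coordinates in which the boundary is $z_1\cdots z_r=0$ and $\Delta$ is $z_1=0$. The monodromy logarithms $N_1,\dots,N_r$ commute, so they lie in $\Lie Q$ by (c). Frames of the canonical extension differ from flat frames by $\exp(\sum_j\pm N_j\log(z_j)/2\pi i)\in Q(\BC)$. Hence the reduction to $Q$ extends over $\Delta$.

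Let $x\in\Xbf^\vee$ be the Hodge filtration at a point of $\Delta$, read in such a frame. By the nilpotent orbit theorem \cite[4.12]{Schm}, $\exp(it\sum_jN_j)x$ lies in $\Xbf^+$ for large $t$. By (b) this gives $x\in\Xbf^\vee_Q$. So $\sigma|_\Delta$ factors through $[Q\bs\Xbf^\vee_Q]$, and the pullback in cohomology factors as
\[
H^\bullet_{\Gbf}(\Xbf^\vee)\longrightarrow H^\bullet_Q(\Xbf^\vee_Q)\longrightarrow H^\bullet(\Delta).
\]
The ring $H^\bullet_Q(\mathrm{pt})$ is generated by Chern classes of representations of the Levi quotient of $Q$. On such a representation $N_1$ acts by zero. The associated bundle on $\Delta$ thus carries a flat logarithmic connection with nilpotent residues. So the second map kills $H^{>0}_Q(\mathrm{pt})$.

By (b), $H^\bullet(\Xbf^\vee_Q)=H^\bullet(\Ybf^\vee)$ is concentrated in even degrees. It is therefore the quotient of $H_Q^\bullet(\Xbf^\vee_Q)$ by the ideal generated by $H^{>0}_Q(\mathrm{pt})$. Hence $\tau(\alpha)|_\Delta$ depends only on $\iota_\Ybf^*\alpha$.
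\end{proof}

A differential form on $\Xbf^+$ is called \emph{invariant} if it is fixed by $\Gbf(\BR)^+$. Norms are taken with respect to an invariant metric.

\begin{lemma}\label{Average}
Let $a$ be a closed form on $S$ with compact support. There is a uniformly bounded sequence $(a_n)$ of closed forms on $S$ with compact support that converges pointwise to an invariant form $a_\infty$. One has $\int_Sa\wedge\eta=\int_Sa_\infty\wedge\eta$ for all invariant forms $\eta$.
\end{lemma}

\begin{proof}
Consider the bounded continuous forms on $\Xbf^+$ that are fixed by a subgroup $\Gamma'\subset\Gamma$ of finite index. We give them the $L^2$-norm on $\Gamma'\bs\Xbf^+$, with total volume normalized to $1$. The group $\Gbf(\BQ)^+$ acts unitarily on the completion. The closed convex hull of the orbit of $a$ has a unique element $a_\infty$ of minimal norm, and this element is fixed by $\Gbf(\BQ)^+$.

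Choose convex combinations $a_n$ of translates of $a$ that converge to $a_\infty$. After averaging each $a_n$ over its finite $\Gamma$-orbit, we may assume that it is a closed form on $S$ with compact support. The $a_n$ and their first covariant derivatives are uniformly bounded. So they converge locally uniformly, and $a_\infty$ is a continuous form. It is invariant because $\Gbf(\BQ)^+$ is dense in $\Gbf(\BR)^+$. Finally, the normalized integral against $\eta$ is a continuous functional that is constant on the orbit of $a$.
\end{proof}

\begin{proposition}\label{BettiKernel}
The kernel of $H^\bullet(\Xbf^\vee)\to H^\bullet(S)$, $\xi\mapsto\tau(\xi)|_S$, is $\CB$.
\end{proposition}

\begin{proof}
Suppose that $\tau(\xi)|_S=0$. By \cite[8.2.8]{De}, $\tau(\xi)$ is a sum of Gysin images of classes on the boundary divisors. Let $\alpha$ lie in $I=\bigcap_\Ybf\ker\iota_\Ybf^*$. Lemma~\ref{Divisor} and the projection formula give $\int_{\bar S}\tau(\alpha\xi)=0$, and so $\int_{\Xbf^\vee}\alpha\xi=0$. Thus $\xi$ is orthogonal to $I$. By Poincar\'e duality, the orthogonal complement of $I$ is $\CB$.

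For the converse we use Cartan's isomorphism $\xi\mapsto\omega_\xi$ from $H^\bullet(\Xbf^\vee,\BC)$ to the algebra of invariant forms on $\Xbf^+$. We normalize it so that it sends the Chern classes of an equivariant bundle to the Chern forms of an invariant connection. Then $\omega_\xi$ represents $\tau(\xi)|_S$. The choice of connection is irrelevant, since transgression forms are invariant and invariant forms are closed. Hence the isomorphism is compatible with restriction to $\Ybf\subset\Ybf^\vee$.

Let $\xi=\iota_{\Ybf*}\beta$ be homogeneous, and let $a$ be a closed form on $S$ of complementary degree with compact support. By Poincar\'e duality on $S$, it suffices to show that $\int_Sa\wedge\omega_\xi=0$.

Choose $N\in C$ with $\gamma=\exp(N)\in\Gamma$, and put $x_t=\exp(itN)x_0$ for $t\geq1$. The quotient $S_\Ybf=(\Gamma\cap H(\BR)^+)\bs\Ybf$ has finite volume. Since $H$ centralizes $N$, there are well defined maps
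\[
j_t\colon S_\Ybf\longrightarrow S,\qquad hx_1\longmapsto hx_t\qquad(h\in H(\BR)^+).
\]
The map $(\Gamma\cap H(\BR)^+)\bs H(\BR)^+\to\Gamma\bs\Gbf(\BR)^+$ is proper \cite[Theorem 1.13]{Ra}. So the $j_t$ form a proper homotopy over every compact interval.

The Schwarz lemma, applied to the map $s\mapsto\exp(sN)x_0$ from the upper half plane to $\Xbf^+$, shows that the distance from $x_t$ to $\gamma x_t$ tends to $0$ as $t\to\infty$. This is also the distance from $hx_t$ to $\gamma hx_t$ for every $h$. On a compact subset of $S$ the injectivity radius is bounded below. Hence the image of $j_t$ misses any given compact set for large $t$. It follows that $j_1^*$ is zero on cohomology with compact supports.

Take $a_n$ and $a_\infty=\omega_\alpha$ from Lemma~\ref{Average}. We have just seen that $\int_{S_\Ybf}j_1^*a_n\wedge\omega_\beta=0$. By dominated convergence, $\int_{S_\Ybf}j_1^*\omega_\alpha\wedge\omega_\beta=0$. The integrand is an invariant form of top degree on $\Ybf$, so it vanishes. Thus $\iota_\Ybf^*\alpha\cdot\beta=0$, and hence $\alpha\xi=0$. Therefore $\int_Sa\wedge\omega_\xi=\int_S\omega_{\alpha\xi}=0$.
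\end{proof}

\subsection{Relations in the Chow Ring}

We return to the setting of Section~\ref{TAUT} and fix an embedding $\bar F\subset\BC$ over $E$. Let $\Sscr$ be a smooth model of $\Sbf^{\tor}_{K,F}$ in which the closure of the boundary is a relative normal crossings divisor. Let $S_\kappa$ be the complement of this divisor in $\Sscr_\kappa$. By Theorem~\ref{AllModels} there is a ring homomorphism
\[
r\colon H^{2\bullet}(\Xbf^\vee)\longrightarrow A^\bullet(S_\kappa).
\]
Its image is the tautological ring $\CT_\kappa$. Homological equivalence refers to the $\ell$-adic cohomology of $S_{\bar\kappa}$ for a prime $\ell\ne p$.

\begin{theorem}\label{OpenRing}
A class $r(\xi)$ is homologically trivial if and only if $\xi\in\CB$. In particular $\ker r\subset\CB$. Equality holds in each of the following cases.
\begin{enumerate}
\item All proper rational boundary components are points.
\item $\Gbf^{\ad}=\Res_{M/\BQ}\PGSp_{2n}$ for a totally real field $M$.
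\item The adjoint datum is that of $\SO(V)$ for a quadratic space $V$ over $\BQ$ of signature $(n,2)$ with $n\geq3$.
\end{enumerate}
\end{theorem}

\begin{proof}
The hypothesis on $\Sscr$ implies that specialization identifies the $\ell$-adic cohomology of $S_{\bar\kappa}$ with that of $\Sbf_{K,\BC}$, compatibly with cycle classes. The first assertion therefore follows from Proposition~\ref{BettiKernel}. It remains to show $r(\CB)=0$ in the three cases, and we may assume that the boundary is not empty.

In case (1), $\CB=H^{2d}(\Xbf^\vee)$. Every component of $\Sscr_\kappa$ meets the boundary. So every closed point of $S_\kappa$ lies on a closed affine curve in $S_\kappa$. The normalization of this curve has finite Picard group, as $\kappa$ is finite. Hence $A^d(S_\kappa)=0$.

In the other cases it suffices to find $\alpha\in A^\bullet(\Hdg)$ such that $\bar\alpha$ generates $\CB$ and $\sigma^*\alpha$ vanishes in the Chow ring of each $S=\Gamma\bs\Xbf^+$. Indeed, it then vanishes on $\Sbf_{K,F}$, and so does its specialization to $S_\kappa$. We may replace $\Gamma$ by a subgroup of finite index when checking this.

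In case (2), $\Xbf^\vee$ is a product of $[M:\BQ]$ Lagrangian Grassmannians $\mathrm{LG}_n$. Every $\Ybf^\vee$ lies in a translate of the largest one, which is the product of the subvarieties $\mathrm{LG}_{n-1}$. Restriction to this product is surjective in cohomology, so its class generates $\CB$. Now $\mathrm{LG}_{n-1}$ is the locus of Lagrangians containing a fixed vector, which is the transversal zero locus of a section of the universal quotient bundle. Up to sign, we may thus take for $\alpha$ the top Chern class of the Hodge bundle of the abelian scheme of dimension $n[M:\BQ]$ over $S$. This class vanishes in $A^\bullet(S)$ by van der Geer \cite{vdG}.

In case (3), we may assume by (1) that $V$ has Witt index $2$. Then $\Xbf^\vee$ is a quadric and the largest $\Ybf^\vee$ is a line. So $\CB$ is generated by $\lambda^{n-1}$, where $\lambda$ is the first Chern class of the tautological line bundle. We show by induction on $n\ge2$ that $\lambda^{n-1}=0$ in $A^\bullet(S)$ for all $V$ of Witt index $2$. For the moduli of K3 surfaces this relation is due to van der Geer and Katsura \cite{vdGK}.

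If $n=2$, then $S$ is commensurable with a product of two modular curves. The product of the two discriminant forms has no zeros, so $\lambda=0$.

Let $n\geq3$. Write $V$ as the sum of two hyperbolic planes and a positive definite space $V_0$. Choose an even lattice $\Lambda\subset V$ of level $N$ and a nonzero $v_0\in\Lambda\cap V_0$, of norm $m_0$. Let $Z(m)$ be the special divisor of the vectors of norm $m$ in $\Lambda$. We use the following theorem of Bruinier \cite[Theorem 1.1]{Br}. Given an infinite set of positive integers represented by $\Lambda$, with bounded valuation at the primes dividing $2N$, there is a Borcherds product of nonzero weight whose divisor is supported on the corresponding $Z(m)$.

Apply this to the integers $m_0t^2$ with $t$ prime to $2N$. We find that $\lambda$ is a rational combination of components of the divisors $Z(m_0t^2)$. Each component is the finite image of a locally symmetric variety for a space $v^\perp$, and $v^\perp\cong v_0^\perp$ by Witt's theorem. This space has signature $(n-1,2)$ and Witt index $2$. By induction $\lambda^{n-2}$ vanishes on these varieties, and the projection formula gives $\lambda^{n-1}=0$.
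\end{proof}

\section{Applications}\label{APP}

\subsection{Chern Classes of de Rham Local Systems}

Let $X$ be a smooth projective $F$-scheme and $D\subset X$ a normal crossings divisor. Let $\BL$ be a de Rham local system of free $\BZ_p$-modules of rank $s$ on $X\setminus D$, with unipotent geometric monodromy along $D$. By \cite[\S3.2]{DLLZ1} it has an associated filtered logarithmic connection $\CV$ on $X$, whose graded pieces $\gr^j\CV$ are vector bundles. On the pro-Kummer-\'etale site, $\BL\otimes\widehat\CO$ carries the increasing Hodge-Tate filtration, and
\begin{equation}\label{EqHT}
\gr_j(\BL\otimes\widehat\CO)\cong\gr^j\CV\otimes\widehat\CO(-j);
\end{equation}
see \cite[\S2.2]{RC}.

\begin{theorem}\label{DeRham}
The classes $c_i(\CV)$, $i>0$, are zero modulo $p$. Every Schur polynomial in the Chern classes of a bundle $\Fil^a\CV$ is effective modulo $p$.
\end{theorem}

\begin{proof}
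We may assume that $X$ is connected. Let $X_\infty$ be a tower that trivializes $\BL$ and $\BZ_p(1)$. On it, the Hodge-Tate filtration defines a map to the scheme $\Hscr$ of flags in $O^s$ of the given type. Let $\CW_j$ be the graded pieces of the universal flag and put $\CE_j=\gr^j\CV$. By Lemma~\ref{Kummer} and \eqref{EqHT} we obtain $\pi\colon Z\to\Hscr_F^{\ad}$ and isomorphisms $\pi^*\CW_j\cong\CE_j|_Z$. The group $\Pi$ acts through $\GL_s(\BZ_p)$ and the cyclotomic character, so it preserves the lattices. This is a period datum.

On $\Hscr_\kappa$ one has $\prod_jc(\CW_j)=1$. Moreover $\prod_{j\geq a}c(\CW_j)$ is the total Chern class of a universal quotient bundle, whose Schur polynomials are Schubert classes or zero. Both claims now follow from Theorem~\ref{General}.
\end{proof}

For example, let $f\colon Y\to X\setminus D$ be smooth and proper, and suppose that $R^if_*\BQ_p$ has unipotent monodromy along $D$. Then $R^if_*\BZ_p$ modulo torsion is de Rham, and $\CV$ is Deligne's extension of the Gauss-Manin bundle $H^i_{\rm dR}$ \cite{DLLZ1}. So the Chern classes of this bundle are zero modulo $p$.

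\subsection{Hirzebruch-Mumford Proportionality}

On the model of Theorem~\ref{RingModel}, proportionality holds on each irreducible component of the special fiber separately.

\begin{corollary}
Let $\Sscr$ and $u$ be as in Theorem~\ref{RingModel}, and write $[\Sscr_\kappa]=\sum_Vm_V[V]$ as a sum over the irreducible components. There are rational numbers $R_V\ge0$ such that for all $\alpha\in A^d(\Hdg)$
\[
\deg\bigl(u(\bar\alpha)\cap[V]\bigr)=(-1)^dR_V\int_{\Xbf^\vee}\bar\alpha,\qquad
\deg\sigma^*\alpha=(-1)^d\Bigl(\sum_Vm_VR_V\Bigr)\int_{\Xbf^\vee}\bar\alpha .
\]
\end{corollary}

\begin{proof}
The space $H^{2d}(\Xbf^\vee)$ is spanned by the class of a point. The first formula for this class defines $R_V$, and $R_V\geq0$ by Theorem~\ref{RingModel}\,(2). The second formula follows from Theorem~\ref{RingModel}\,(1).
\end{proof}

\section{Examples}\label{EXAMPLE}

\subsection{Hilbert-Blumenthal Case}\label{Hilbert}

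Let $M$ be a totally real field of degree $d\geq2$. The logarithmic cotangent bundle of a Hilbert modular variety for $M$ is a sum of $d$ automorphic line bundles. Let $\lambda_1,\dots,\lambda_d$ be their Chern classes. Then
\[
H^{2\bullet}(\Xbf^\vee)=\BQ[\lambda_1,\dots,\lambda_d]/(\lambda_1^2,\dots,\lambda_d^2).
\]
By Theorem~\ref{AllModels}, each $\lambda_i^2$ is zero modulo $p$ and each $\lambda_i$ is effective modulo $p$. This holds at every level and for every $p$, however ramified it is in $M$.

In characteristic $0$ the class $\lambda_i$ is not effective, because there are no nonzero Hilbert modular forms of weight $(k,0,\dots,0)$ with $k>0$. So the effective cycles produced by the period map do not lift in general.

\subsection{Unitary Case}

Let $\Gbf$ be the similitude group of an isotropic hermitian space of signature $(a,b)$ over an imaginary quadratic field. Then $\Xbf^\vee=\mathrm{Gr}(a,a+b)$, and the largest $\Ybf^\vee$ is the Schubert variety $\mathrm{Gr}(a-1,a+b-2)$, of codimension $a+b-1$. By Theorem~\ref{OpenRing}, the map $r$ is injective in degrees $<a+b-1$ and
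\[
\dim\CT_\kappa\geq\binom{a+b}{a}-\binom{a+b-2}{a-1}.
\]
For $b=1$ the boundary components are points, and $\CT_\kappa\cong\BQ[\lambda]/(\lambda^a)$ with $\lambda$ of degree $1$.

\subsection{Exceptional Case}

Let $\Gbf$ be absolutely simple of type $E_7$ and of $\BQ$-rank $3$. Then $\Xbf^\vee$ is the Freudenthal variety of dimension $27$, whose cohomology has dimension $56$. For every $p$, including $p=2$, this ring embeds into the Chow ring of the special fiber of a model as in Theorem~\ref{RingModel}. The largest $\Ybf^\vee$ is a Schubert variety isomorphic to a quadric of dimension $10$. So $\CB$ has dimension $12$ and starts in degree $17$. For a model as in Theorem~\ref{OpenRing}, the tautological ring of the open Shimura variety therefore has dimension $44$ modulo homological equivalence.

\end{document}
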